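\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype,booktabs,array}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Haar}{\mathfrak h}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\one}{\mathbf1}
\title{Sequential invariance tests and the spectral gap\\
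of Kac's walk in every representation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We determine, up to absolute constants, the spectral gap of Kac's walk in every irreducible representation of $\SO(n)$. If the highest weight has $r$ nonzero rows, the gap is of order $r/n$, whatever the lengths of the rows. The proof turns a vector of low energy into a vector fixed by a large coordinate subgroup, by testing the coordinates one at a time. Each test disturbs the later ones. The only disturbance that could accumulate comes from quadratic harmonics, and after averaging it has a favorable sign. Since the estimate is spectral, it transfers to angle laws without a density. For uniform angles, and for fixed algebraic angles such as $\pm\pi/4$, polynomials of degree $t$ equilibrate in relative error after $\Theta\bigl(n\log\binom{n+t}{t}\bigr)$ steps, for every $t\ge2$. The Wasserstein mixing time is $O(n^2\log n)$ for these laws, and $O(n^2\log^3n)$ for every law that does not confine the walk to a finite group. For finitely supported laws this identifies the exponent of the mixing time, but not its logarithmic factor.
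\end{abstract}

\begingroup\small\tableofcontents\endgroup

\section{Introduction and results}\label{sec:intro}
Let $n\ge3$ and $N=\binom n2$. Fix a probability $\rho$ on the circle that is invariant under $\theta\mapsto-\theta$. One step of Kac's walk picks a uniform pair $i<j$ and an independent angle $\theta$ of law $\rho$, and multiplies on the left by the coordinate rotation $R_{ij}(\theta)$. Write $X_T$ for the position after $T$ steps and $\Haar$ for Haar probability on $\SO(n)$.

The irreducible representations $V_\lambda$ are indexed by integer highest weights $\lambda_1\ge\dots\ge\lambda_{\lfloor n/2\rfloor}$, all nonnegative except that for even $n$ the last entry may have either sign and is bounded in modulus by its predecessor. Let $r(\lambda)$ be the number of nonzero entries, or \emph{rows}. If $P_{ij}$ projects onto the vectors fixed by all $R_{ij}(\theta)$, the uniform-angle walk acts as $I-H$, where
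\[
 H=\frac1N\sum_{i<j}(I-P_{ij}).
\]
Denote by $\gamma_n(\lambda)$ the least eigenvalue of $H$ on $V_\lambda$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c_0>0$ such that, for every $n\ge3$ and every highest weight $\lambda$,
\begin{equation}\label{eq:main}
 c_0\,\frac{r(\lambda)}n\le\gamma_n(\lambda)\le2\,\frac{r(\lambda)}n .
\end{equation}
\end{theorem}

The minimum of $\gamma_n(\lambda)$ over $\lambda\ne0$ is the classical gap, of order $1/n$. The new content is the factor $r(\lambda)$, which can be as large as $n/2$. Each row also contributes one factor to the dimension of $V_\lambda$. The two effects balance row by row, and this makes Fourier bounds efficient.

Call $\rho$ \emph{nondegenerate} if it is not concentrated on multiples of $\pi/2$. Otherwise the walk only visits signed permutation matrices. Let $\nu$ be the step law of the same walk on $\SO(3)$, and let $\widehat\nu(\ell)$ be its average on spherical harmonics of degree $\ell$. Put
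\begin{equation}\label{eq:g}
 g_\rho(M)=1-\max_{1\le\ell\le M}\norm{\widehat\nu(\ell)} .
\end{equation}
This quantity does not involve $n$. We call $\rho$ \emph{gapped} if $\inf_Mg_\rho(M)>0$. By known results, recalled in Lemma~\ref{lem:local}, every nondegenerate law has $g_\rho(M)\ge c_\rho/\log^2(M+1)$. A law is gapped if it has a nonzero absolutely continuous part, or an atom at some $\theta\notin\frac\pi2\mathbb Z$ with $\cos\theta$ algebraic.

\begin{theorem}[Polynomials of every degree]\label{thm:poly}
Let $\rho$ be nondegenerate, $t\ge2$, $0<\eta\le1/2$, and $D_t=\binom{n+t}t$. If
\[
 T\ge\frac{Cn}{g_\rho(t)}\Bigl(\log D_t+\log\frac1\eta\Bigr),
\]
then for every starting point and every polynomial $f$ of degree at most $t$ in the matrix entries,
\begin{equation}\label{eq:poly}
 \Bigl|\E f(X_T)-\int f\,d\Haar\Bigr|\le\eta\,\inf_{a}\norm{f-a}_{L^1(\Haar)} .
\end{equation}
Conversely, let $n$ exceed an absolute constant, $X_0=I$, and $T\le\frac n{128}\log D_t$. For every angle law there is a nonzero square $f$ of degree at most $t$ with $\E f(X_T)\ge2\norm f_{L^2(\Haar)}$.
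\end{theorem}

The infimum in~\eqref{eq:poly} is over constants. It is at most the Haar standard deviation of $f$, and at most the Haar mean if $f\ge0$. For a gapped law the theorem therefore gives the exact order $n\log D_t$ both for tests of unit variance and for relative error on nonnegative tests. This order is $nt\log(2n/t)$ for $t\le n$ and $n^2\log(2t/n)$ for $t\ge n$.

Let $W_2$ be the Wasserstein distance for the Riemannian metric induced by the Hilbert--Schmidt inner product. The diameter of the group is of order $\sqrt n$, so we write accuracies as $\delta\sqrt n$.

\begin{theorem}[Transport distance]\label{thm:W}
Let $\rho$ be nondegenerate and $0<\delta\le1/2$. From every starting point, $W_2(\operatorname{law}X_T,\Haar)\le\delta\sqrt n$ as soon as
\[
 T\ge C_\rho\,n^2\log(1/\delta)\log^2(n/\delta).
\]
If $\rho$ is gapped, $T\ge C_\rho n^2\log(1/\delta)$ suffices.
\end{theorem}

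\begin{corollary}[The exponent for discrete angles]\label{cor:exponent}
Fix $\epsilon>0$ and a finitely supported nondegenerate $\rho$. For large $n$, the time needed to reach $W_2$-distance $\epsilon$ lies between $c_\rho n^2$ and $C_{\rho,\epsilon}n^2\log^3n$. For a gapped law the upper bound is $C_{\rho,\epsilon}n^2\log n$.
\end{corollary}

The logarithm between these bounds is not removed here. Section~\ref{sec:limits} shows that it is necessary when the sequence of planes is frozen.

\subsection{Why the coordinates are tested one at a time}
The representation $V_\lambda$ contains a nonzero vector fixed by $\SO(n-d)$ exactly when $d\ge r(\lambda)$. Suppose that a unit vector has energy $h$ for $H$. To prove the lower bound in~\eqref{eq:main}, we must build from it an exactly invariant vector at the price of discarding $O(hn)$ coordinates.

We keep a set $A$ of accepted coordinates and a vector fixed by the rotations of $A$. A new coordinate $j$ is tested by the projection onto vectors fixed by the rotations of $A\cup\{j\}$. We pass to one of the two orthogonal components, with probability equal to its squared norm, and accept or discard $j$ accordingly. The first test fails with probability $O(h)$. If the tests commuted, so would the later ones.

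They do not commute. When $|A|=k$, one test can change the failure probability of another by a relative amount $1/k$. A direct estimate then loses a power of $n$, because the harmonic series diverges. We show that the term of order $1/k$ has the form $-\ip{z_i}{z_j}/(k+1)$, where $z_i$ depends on $i$ and not on $j$. Its average over pairs is the negative of a square, apart from a small diagonal term. Everything else is $O(k^{-3/2})$ and can be summed.

\subsection{A reading map and the ledger of errors}
Section~\ref{sec:history} places the results in the literature and is not used later. Section~\ref{sec:elementary} contains the harmonic analysis. The estimate for a single test is in Section~\ref{sec:one}, and Section~\ref{sec:run} deduces Theorem~\ref{thm:main}. General angle laws enter in Section~\ref{sec:angles}. The two mixing theorems are proved in Sections~\ref{sec:poly} and~\ref{sec:W}.

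With $k$ accepted and $u$ untested coordinates, the expected relative increase of the failure probability in one test has three sources.
\begin{center}\small
\begin{tabular}{p{0.58\textwidth}p{0.30\textwidth}}
\toprule
Source & Order of the upper bound\\
\midrule
Quadratic harmonics, after completing the square & $1/(ku)$\\
Identification of their contribution with $\ip{z_i}{z_j}$ & $k^{-3/2}$\\
Harmonics of degree at least four & $k^{-2}$\\
\bottomrule
\end{tabular}
\end{center}
Each row has a bounded sum along any run in which at least half of the coordinates tested so far have been accepted.

\section{Historical background and related work}\label{sec:history}

\subsection{The gap, and the spectrum beyond it}
Kac~\cite{Kac} introduced the walk on the sphere as a model of energy-conserving collisions, and conjectured that its gap has order $1/n$. Diaconis and Saloff-Coste~\cite{DSC} gave polynomial bounds on the sphere and on the group. Janvresse~\cite{Jan} proved the conjecture. The exact gap, $(n+2)/(2n(n-1))$ for both processes, is due to Carlen, Carvalho and Loss~\cite{CCL} and to Maslen~\cite{Mas}, who studied the eigenvalues by representation theory. Caputo~\cite{Cap} found a shorter argument. We know of no earlier lower bound that is proportional to the number of rows and uniform in the highest weight.

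A finite model for such a bound is the random transposition walk. The character formula used by Diaconis and Shahshahani~\cite{DS} shows that its gap in the representation $\lambda$ of $S_n$ has order $(n-\lambda_1)/n$. Here $n-\lambda_1$ is the least $d$ for which $S_{n-d}$ has a fixed vector. Theorem~\ref{thm:main} is the same statement for coordinate rotations. Characters also govern rotations in a uniformly random plane~\cite{HJ}. They are not available for coordinate planes, since the step law is not invariant under conjugation.

\subsection{Angles with and without a density}
Oliveira~\cite{Oli} proved Wasserstein mixing in $O(n^2\log n)$ steps for uniform angles, improving on~\cite{DSC}, and treated a non-uniform variant. Pillai and Smith~\cite{PS} reached the same order in total variation. Few-column and low-degree tests are the subject of Pillai, Smith and Vaikuntanathan~\cite{PSV}. We claim no improvement of the Wasserstein bounds for uniform angles.

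The couplings of~\cite{Oli,PS} shift the angles by small amounts, which is impossible for an atomic law. Atomic laws are natural in computation; rotations by $\pi/4$, for instance, are used for dimension reduction by Jain, Pillai, Sah, Sawhney and Smith~\cite{JPSSS}. Bourgain~\cite{Bou} obtained bounds polynomial in the dimension for a unitary walk built from a finite set of two-level gates. The standard route to such results combines a gap in a group of fixed size~\cite{BG,BdS,Var} with a gap for the Haar-gate walk, as in the work of Brand\~ao, Harrow and Horodecki~\cite{BHH} on random circuits. We follow that route, with Theorem~\ref{thm:main} as the second ingredient. The table shows what is gained for a gapped law.
\begin{center}\small
\begin{tabular}{p{0.36\textwidth}p{0.25\textwidth}p{0.25\textwidth}}
\toprule
Test & From the classical gap & From Theorem~\ref{thm:main}\\
\midrule
Degree $t\le n^{1-c}$ & $O(nt\log n)$ & $\Theta(nt\log n)$\\
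Degree $t=n$ & $O(n^2\log n)$ & $\Theta(n^2)$\\
Degree $t=n^2$ & $O(n^3)$ & $\Theta(n^2\log n)$\\
$W_2$, fixed accuracy & $O(n^3\log n)$ & $O(n^2\log n)$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Ideas taken from earlier work}
The numbers $\varphi^b_\ell(0)$ below are the eigenvalues of the correlation operator of~\cite{CCL}. The observation that the only one of order $1/b$ is negative is central to that paper. We use the same sign for a different purpose, namely for many enlargements of one subgroup rather than many reductions of it. Nearly commuting projections onto local ground spaces are the basis of Nachtergaele's martingale method~\cite{Nach}. A linear relation between energy and the number of defective sites is what is called soundness for quantum locally testable codes~\cite{AE}, and our tests are projective measurements in the usual quantum sense.

\section{Subgroup projections and elementary estimates}\label{sec:elementary}
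Fix a finite-dimensional unitary representation $V$ of $\SO(n)$, with the action written $v\mapsto gv$. For $A\subset\{1,\dots,n\}$, let $G_A$ be the group of rotations that fix $e_i$ for all $i\notin A$. Let $P_A$ be the orthogonal projection onto the $G_A$-fixed vectors. We abbreviate $A\cup\{i\}$ to $A\cup i$. If $A\subset B$, then $P_AP_B=P_BP_A=P_B$.

\begin{lemma}[Rows and fixed vectors]\label{lem:rows}
Let $0\le d\le n-2$. The space $V_\lambda$ has a nonzero vector fixed by $\SO(n-d)$ if and only if $d\ge r(\lambda)$.
\end{lemma}
\begin{proof}
By the branching rule~\cite[Chapter 8]{GW}, the weights $\kappa$ that occur on restriction from $\SO(m)$ to $\SO(m-1)$ are those with $|\lambda_i|\ge|\kappa_i|\ge|\lambda_{i+1}|$, where missing entries are zero. Thus one restriction removes at most one row. Deleting the first row and taking absolute values gives an admissible $\kappa$. Iterate $d$ times.
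\end{proof}

\subsection{Vectors with a pole}
Let $|B|=b\ge3$. Write $\Pi^B_\ell$ for the projection onto the $G_B$-isotypic component of spherical harmonics of degree $\ell$ on $S^{b-1}$. It commutes with $G_B$, and $\Pi_0^B=P_B$. We say that $v$ has \emph{pole $i$ in $B$} if $i\in B$ and $v$ is fixed by $G_{B\setminus i}$.

We use the following classical facts about zonal spherical functions~\cite[Chapter 9]{VK}. A vector with pole $i$ is the sum of its components $\Pi_\ell^Bv$, and each component has pole $i$. If $v,v'$ have pole $i$ and $g\in G_B$, then
\begin{equation}\label{eq:zonal}
 \ip{gv}{v'}=\sum_{\ell\ge0}\varphi^b_\ell\bigl(\ip{ge_i}{e_i}\bigr)\,\ip{\Pi^B_\ell v}{\Pi^B_\ell v'} .
\end{equation}
Here $\varphi^b_\ell$ is the Gegenbauer polynomial of degree $\ell$ for $S^{b-1}$, normalized by $\varphi^b_\ell(1)=1$. It vanishes at zero for odd $\ell$, and
\[
 \varphi^b_2(s)=\frac{bs^2-1}{b-1},\qquad
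 \varphi^b_{2p}(0)=(-1)^p\prod_{j=1}^p\frac{2j-1}{b+2j-3}.
\]
Every factor in the product is at most one. Hence
\begin{equation}\label{eq:values}
 \varphi^b_2(0)=-\frac1{b-1},\qquad
 |\varphi^b_\ell(0)|\le\frac3{b^2-1}\quad(\ell\ne0,2).
\end{equation}

\begin{lemma}[Two different poles]\label{lem:poles}
Let $x$ have pole $j$ and $y$ have pole $i\ne j$ in $B$. For any $w\in G_B$ with $we_j=e_i$,
\begin{equation}\label{eq:twopoles}
 \ip xy=\sum_{\ell\ge0}\varphi^b_\ell(0)\,\ip{w\Pi_\ell^Bx}{\Pi^B_\ell y}.
\end{equation}
In particular,
\begin{equation}\label{eq:angle}
 |\ip xy-\ip{P_Bx}{P_By}|\le\frac{\norm x\norm y}{b-1}.
\end{equation}
If moreover $P_Bx=0$, then
\begin{equation}\label{eq:angle2}
 \Bigl|\ip xy+\frac{\ip{w\Pi^B_2x}{\Pi^B_2y}}{b-1}\Bigr|\le\frac{3\norm x\norm y}{b^2-1}.
\end{equation}
\end{lemma}
\begin{proof}
The vector $wx$ has pole $i$, and $\ip{w^{-1}e_i}{e_i}=0$. Apply~\eqref{eq:zonal} with $v=wx$, $v'=y$ and $g=w^{-1}$. The two inequalities follow from~\eqref{eq:values} and Cauchy--Schwarz.
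\end{proof}

Take $|B|=3$ and two distinct pairs $e,e'\subset B$. By~\eqref{eq:angle}, $\norm{P_eP_{e'}}\le1/2$ on the range of $I-P_B$. The sum of the two projections has norm at most $3/2$ there, so
\begin{equation}\label{eq:triple}
 I-P_B\preceq2(I-P_e)+2(I-P_{e'}).
\end{equation}

\subsection{The quadratic component in two nested groups}
\begin{lemma}\label{lem:quadratic}
Let $|A|=k\ge2$, let $i,j\notin A$ be distinct, and put $B=A\cup\{i,j\}$. Then
\[
 \norm{(\Pi_2^{A\cup i}-\Pi_2^B)P_{A\cup j}}\le3k^{-1/2}.
\]
\end{lemma}
\begin{proof}
All three projections commute with each $\Pi_\ell^B$. It is therefore enough to consider a unit vector $y=\Pi^B_\ell y$ with pole $i$ in $B$. It is fixed by $G_A$, so it also has pole $i$ in $A\cup i$. The numbers $a_p=\norm{\Pi_p^{A\cup i}y}^2$ sum to one. We must bound $a_2$ when $\ell\ne2$, and $1-a_2$ when $\ell=2$.

Compute $\ip{gy}y$ for $g\in G_{A\cup i}$ by~\eqref{eq:zonal}, once in each group. This gives
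\begin{equation}\label{eq:connection}
 \varphi^{k+2}_\ell(s)=\sum_pa_p\varphi_p^{k+1}(s),\qquad -1\le s\le1.
\end{equation}
For $\ell=0$ we have $a_2=0$. For $\ell=2$, comparison of the coefficients of $s^2$ gives $a_2=k(k+2)/(k+1)^2$, so $1-a_2=(k+1)^{-2}$.

Now let $\ell\ne0,2$, so that $|\varphi^{k+2}_\ell(0)|\le3/k^2$. The vector $x=P_{A\cup i}y$ has pole $j$ in $B$. By~\eqref{eq:twopoles},
$\norm x^2=\ip xy\le|\varphi_\ell^{k+2}(0)|\norm x$.
Since $\norm x\le1$, it follows that $a_0=\norm x^2\le3/k^2$. Put $s=0$ in~\eqref{eq:connection} and use~\eqref{eq:values} with $b=k+1$:
\[
 \frac{a_2}k=a_0-\varphi_\ell^{k+2}(0)+\sum_{p\ne0,2}a_p\varphi_p^{k+1}(0)\le\frac9{k^2}.
\]
Thus $a_2\le9/k$.
\end{proof}

\section{One test, and the sign of the quadratic term}\label{sec:one}
A \emph{state} is a triple $(A,U,\psi)$. Here $A$ and $U$ are disjoint sets of coordinates, $|A|\ge2$, and $\psi$ is a unit vector fixed by $G_A$. Write $Q_i=P_{A\cup i}$. When $U$ is nonempty, put
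\[
 p_i=\norm{(I-Q_i)\psi}^2,\qquad x(A,U,\psi)=\frac1{|U|}\sum_{i\in U}p_i .
\]
A \emph{test} chooses $j\in U$ uniformly and moves to one of two states:
\[
\begin{aligned}
 \text{pass:}&\quad\bigl(A\cup j,\ U\setminus j,\ Q_j\psi/\sqrt{1-p_j}\bigr)
 &&\text{with probability }1-p_j,\\
 \text{fail:}&\quad\bigl(A,\ U\setminus j,\ (I-Q_j)\psi/\sqrt{p_j}\bigr)
 &&\text{with probability }p_j.
\end{aligned}
\]
Both are states, since $Q_j\psi$ is fixed by $G_{A\cup j}\supset G_A$. The number $x$ is the probability that the test fails.

\begin{proposition}\label{prop:one}
Let $|A|=k\ge2$ and $|U|=u\ge2$. If $x'$ is the value of $x$ after one test, then
\begin{equation}\label{eq:drift}
 \E x'\le\Bigl(1+\frac{160}{k^{3/2}}+\frac2{k(u-1)}\Bigr)x .
\end{equation}
\end{proposition}
\begin{proof}
The outcome probabilities cancel the normalizations. Thus $\E x'$ is the average, over ordered pairs $i\ne j$ in $U$, of
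\[
 E_{ij}=\norm{(I-P_{A\cup\{i,j\}})Q_j\psi}^2+\norm{(I-Q_i)(I-Q_j)\psi}^2.
\]

\paragraph{Reduction to one inner product.}
Fix $i\ne j$ and set
\[
 B=A\cup\{i,j\},\quad\psi^\circ=(I-P_B)\psi,\quad\omega=\norm{\psi^\circ},\quad
 \alpha=Q_i\psi^\circ,\quad\beta=Q_j\psi^\circ .
\]
Then $\alpha$ has pole $j$ in $B$, $\beta$ has pole $i$, and $P_B\alpha=P_B\beta=0$. Also $p_i=\omega^2-\norm\alpha^2$. The first term of $E_{ij}$ is $\norm\beta^2$. As $(I-Q_j)\psi=\psi^\circ-\beta$, the second is $\omega^2-\norm\beta^2-\norm{\alpha-Q_i\beta}^2$. Since $\ip\alpha{Q_i\beta}=\ip\alpha\beta$,
\begin{equation}\label{eq:Eij}
 E_{ij}=\omega^2-\norm{\alpha-Q_i\beta}^2\le p_i+2\re\ip\alpha\beta .
\end{equation}
We shall need a bound on $\omega$. Inequality~\eqref{eq:angle} gives
$\norm{\alpha-\beta}^2\ge\frac k{k+1}(\norm\alpha^2+\norm\beta^2)$.
On the other hand, $\alpha-\beta=(Q_i-Q_j)\psi$ has squared norm at most $2(p_i+p_j)$. Hence $\norm\alpha^2\le3(p_i+p_j)$, and
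\begin{equation}\label{eq:omega}
 \omega^2\le4(p_i+p_j).
\end{equation}

\paragraph{Vectors that depend on one index.}
Fix a coordinate $a\in A$, the same for all pairs. For $i\in U$, let $w_i$ be the quarter-turn in the plane $\{i,a\}$ with $w_ie_i=e_a$. Define
\[
 v_i=\Pi_2^{A\cup i}\psi,\qquad z_i=w_iv_i .
\]
We have $\norm{z_i}^2\le p_i$, because $\Pi_2^{A\cup i}Q_i=0$. For our fixed pair, $v_i=\Pi_2^{A\cup i}\psi^\circ$, so $v_i$ and $v_j$ have norm at most $\omega$.

The vector $v_i$ is fixed by $G_A$. Therefore $z_i$ is fixed by $w_iG_Aw_i^{-1}=G_{(A\setminus a)\cup i}$. In the set $B'=B\setminus a$, of size $k+1$, this says that $z_i$ has pole $j$. Likewise $z_j$ has pole $i$. By~\eqref{eq:angle},
\begin{equation}\label{eq:z1}
 |\ip{z_i}{z_j}-\ip{P_{B'}z_i}{P_{B'}z_j}|\le\omega^2/k .
\end{equation}
Conjugation by $w_i$ exchanges the coordinates $i$ and $a$. It carries $G_{A\cup j}$ to $G_{B'}$, so
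\[
 P_{B'}z_i=w_iQ_jv_i,\qquad P_{B'}z_j=w_jQ_iv_j .
\]

\paragraph{Identification of the main term.}
Write $\Pi=\Pi_2^B$. It commutes with $Q_j$, and hence
\[
 Q_jv_i-\Pi\beta=Q_j(\Pi_2^{A\cup i}-\Pi)\psi^\circ .
\]
By the adjoint of Lemma~\ref{lem:quadratic}, this has norm at most $3\omega k^{-1/2}$. The same bound holds for $Q_iv_j-\Pi\alpha$. All four of the vectors $Q_jv_i$, $Q_iv_j$, $\Pi\alpha$, $\Pi\beta$ have norm at most $\omega$. Together with~\eqref{eq:z1}, this gives
\begin{equation}\label{eq:z2}
 |\ip{z_i}{z_j}-\ip{w_i\Pi\beta}{w_j\Pi\alpha}|\le7\omega^2k^{-1/2}.
\end{equation}
The rotation $w=w_i^{-1}w_j$ lies in $G_B$ and sends $e_j$ to $e_i$. Apply~\eqref{eq:angle2} to $\alpha,\beta$ with this $w$ and $b=k+2$, and then use~\eqref{eq:z2}:
\begin{equation}\label{eq:key}
 \re\ip\alpha\beta
 \le-\frac{\re\ip{w_j\Pi\alpha}{w_i\Pi\beta}}{k+1}+\frac{3\omega^2}{k^2}
 \le-\frac{\re\ip{z_i}{z_j}}{k+1}+\frac{10\omega^2}{k^{3/2}} .
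\end{equation}

\paragraph{Completing the square.}
Since $z_i$ does not depend on $j$,
\[
 \sum_{i\ne j}\re\ip{z_i}{z_j}=\Bigl\|\sum_{i\in U}z_i\Bigr\|^2-\sum_{i\in U}\norm{z_i}^2\ge-ux .
\]
Insert~\eqref{eq:key} in~\eqref{eq:Eij} and average over the $u(u-1)$ pairs. By~\eqref{eq:omega}, the average of $\omega^2$ is at most $8x$. This proves~\eqref{eq:drift}.
\end{proof}

\begin{example}[The sign in the smallest case]
Let $V$ be the traceless symmetric matrices. Take $\psi$ diagonal, with entry $m$ on $A$ and entries $m+d_i$ on $U$. Then $p_i$ is close to $d_i^2$. Accepting $j$ moves the common entry on $A$ by $d_j/(k+1)$, which changes $d_i^2$ by about $-2d_id_j/(k+1)$. This may be positive for one pair, but its sum over all $i,j$ is not. The vectors $z_i$ replace the numbers $d_i$ in a general representation.
\end{example}

\section{Running the tests through all coordinates}\label{sec:run}
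\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $r=r(\lambda)$. By Lemma~\ref{lem:rows}, some unit vector in $V_\lambda$ is fixed by $G_A$ with $|A|=n-r$. At most $r(n-1)$ pairs are not contained in $A$. Its energy is at most $r(n-1)/N=2r/n$, which is the upper bound.

For the lower bound, let $\psi\in V_\lambda$ be a unit vector and $h=\ip\psi{H\psi}$. If $h=0$, then $\psi$ is fixed by all coordinate rotations and $r=0$. So let $h>0$, and put
\[
 K=e^{540},\qquad q=32Kh .
\]
We shall prove that $r\le50qn$, which gives the theorem with $c_0=1/(1600K)$. Since $r\le n/2$, we may assume $q\le1/100$.

\paragraph{The initial state.}
Choose a uniform pair $A_0$. With probability $\norm{P_{A_0}\psi}^2$, start from the state formed by $A_0$, its complement, and the normalization of $P_{A_0}\psi$. Otherwise abort. The total probability of aborting is $h$. After an abort, all variables introduced below are set to zero.

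Now perform $n-2$ tests. After $s$ of them, let $F_s$ be the number of failures. There are $k_s=2+s-F_s$ accepted and $n-2-s$ untested coordinates. For $s\le n-3$, let $x_s$ be the conditional probability that the next test fails. If $B$ is obtained by adding a uniform third coordinate to $A_0$, then~\eqref{eq:triple} gives
\[
 \E x_0=\E\norm{P_{A_0}(I-P_B)\psi}^2\le\E\norm{(I-P_B)\psi}^2\le4h .
\]

\paragraph{A supermartingale.}
Let $\tau$ be the first $s\ge1$ with $F_s>s/2$, and $\tau=\infty$ if there is none. For $s<\tau$ we have $k_s\ge(s+4)/2$. If also $s\le n-4$, the factor in~\eqref{eq:drift} is at most $1+\varepsilon_s$, where
\[
 \varepsilon_s=160\Bigl(\frac2{s+4}\Bigr)^{3/2}+\frac4{(s+4)(n-3-s)} .
\]
The first terms sum to at most $160\cdot2^{3/2}\int_3^\infty y^{-3/2}dy<530$. By partial fractions, the second terms sum to at most $8(1+\log n)/(n+1)\le8$. Thus $\prod_s(1+\varepsilon_s)\le K$.

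By Proposition~\ref{prop:one}, the process
\[
 Y_s=x_s\one_{\{s<\tau\}}\prod_{m<s}(1+\varepsilon_m)^{-1},\qquad0\le s\le n-3,
\]
is a nonnegative supermartingale. Its maximal inequality gives $\PP\{\max_sY_s>32h\}\le1/8$. Hence, with probability at least $7/8$,
\begin{equation}\label{eq:small}
 x_s\le q\quad\text{for all }s<\tau,\ s\le n-3.
\end{equation}

\paragraph{Counting failures.}
Let $\xi_{s+1}$ be the indicator that $s<\tau$, that $x_s\le q$, and that test $s+1$ fails. Its conditional mean given the past is at most $q$. Any $m$ specified indicators therefore all equal one with probability at most $q^m$. A union bound gives
\[
 \PP\Bigl\{\sum_{m\le s}\xi_m>\frac s2\text{ for some }s\Bigr\}\le\sum_{s\ge1}2^sq^{s/2}\le\frac14 .
\]
By Markov's inequality, $\sum_m\xi_m>4qn$ has probability at most $1/4$ as well.

Since $h+\frac18+\frac14+\frac14<1$, there is a run that does not abort, satisfies~\eqref{eq:small}, and avoids both of these events. On that run, $\xi_m$ records every failure up to and including time $\tau$. A finite $\tau$ would thus give $F_\tau\le\tau/2$, which is impossible. So $\tau=\infty$ and $F_{n-2}\le4qn$.

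The final state contains a unit vector of $V_\lambda$ fixed by $G_A$, with $|A|=n-F_{n-2}$. Lemma~\ref{lem:rows} yields $r\le F_{n-2}\le4qn$.
\end{proof}

\section{From uniform to arbitrary angles}\label{sec:angles}
Two published theorems about a fixed compact group are used here, both for $\SO(3)$.
\begin{itemize}
\item[(V)] Varj\'u~\cite[Theorem 6]{Var}: there are $c>0$ and $M_0$ such that every probability $\nu$ on $\SO(3)$ satisfies, for all $M\ge M_0$,
\[
 1-\max_{1\le\ell\le M}\norm{\widehat\nu(\ell)}\ge\frac c{\log^2M}\Bigl(1-\max_{1\le\ell\le M_0}\norm{\widehat\nu(\ell)}\Bigr).
\]
\item[(BG)] Bourgain--Gamburd~\cite{BG}, see also~\cite[Theorems 1.1 and 1.2]{BdS}: if a symmetric probability $\nu$ is supported on matrices with algebraic entries that generate a dense subgroup, then $\sup_{\ell\ge1}\norm{\widehat\nu(\ell)}<1$.
\end{itemize}

\begin{lemma}[The walk in three dimensions]\label{lem:local}
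If $\rho$ is nondegenerate, then $g_\rho(M)\ge c_\rho/\log^2(M+1)$ for all $M\ge1$. It is gapped if it has a nonzero absolutely continuous part, or an atom at some $\theta\notin\frac\pi2\mathbb Z$ with $\cos\theta$ algebraic.
\end{lemma}
\begin{proof}
For $\theta\notin\frac\pi2\mathbb Z$, the rotations by $\theta$ about the three axes generate a dense subgroup. Indeed, a proper closed subgroup either preserves a line or is tetrahedral, octahedral or icosahedral. In the first case, all its elements of order greater than two have the same axis. In the other cases, two perpendicular axes of the same order greater than two must be fourfold axes of the cube.

The operator $\widehat\nu(\ell)$ is self-adjoint. If its norm were one, strict convexity would give a vector that every element of the support of $\nu$ sends to plus or minus itself. By density it would span an invariant line, which is impossible for $\ell\ge1$. So each norm is less than one, and (V) proves the first assertion.

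In the atomic case, $\nu$ dominates a positive multiple of a probability to which (BG) applies. In the absolutely continuous case, Euler angles show that $\nu^{*3}$ has a nonzero absolutely continuous part. The Riemann--Lebesgue lemma then gives $\limsup_\ell\norm{\widehat\nu(\ell)}<1$.
\end{proof}

Let $\widehat\mu_\rho(\lambda)$ be the average of one step of the walk in $V_\lambda$.

\begin{proposition}\label{prop:norm}
With $c_1=c_0/2$, every $\lambda\ne0$ satisfies
\begin{equation}\label{eq:norm}
 \norm{\widehat\mu_\rho(\lambda)}\le\exp\Bigl(-c_1g_\rho(\lambda_1)\frac{r(\lambda)}n\Bigr).
\end{equation}
\end{proposition}
\begin{proof}
A uniform pair can be chosen by first choosing a uniform triple $B$. The step law is thus the average of copies $\nu_B$ of $\nu$ on the groups $G_B$. The frequencies of a coordinate rotation in $V_\lambda$ are at most $\lambda_1$ in modulus, so the restriction to $G_B$ involves only degrees $\ell\le\lambda_1$. For a unit vector $v$, convexity gives
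\[
 \norm{\widehat\mu_\rho(\lambda)v}^2\le\E_B\norm{\widehat\nu_Bv}^2
 \le1-g_\rho(\lambda_1)\,\E_B\norm{(I-P_B)v}^2 .
\]
We have $I-P_B\succeq I-P_e$ for each pair $e\subset B$. The last expectation is therefore at least $\ip v{Hv}$. Apply Theorem~\ref{thm:main}.
\end{proof}

The matching estimate for dimensions is
\begin{equation}\label{eq:dim}
 \dim V_\lambda\le\prod_{i\le r(\lambda)}D_{|\lambda_i|},\qquad D_m=\binom{n+m}m .
\end{equation}
It holds because $V_\lambda$ occurs in the Schur module with rows $|\lambda_i|$, which occurs in $\bigotimes_i\Sym^{|\lambda_i|}\mathbb C^n$; see~\cite[Chapters 9 and 10]{GW}. At most two highest weights have the same absolute values. Sums over $\lambda$ will now split into one factor for each row.

\section{Polynomials of every degree}\label{sec:poly}
\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Translation preserves degrees and Haar norms, so take $X_0=I$. A polynomial of degree at most $t$ is a combination of matrix coefficients of tensor powers of $\mathbb C^n$ of order at most $t$. Their constituents have $\lambda_1\le t$. Fourier inversion gives
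\[
 \E f(X_T)-\int f\,d\Haar=\int f\,\Phi\,d\Haar,\qquad
 \Phi(g)=\sum_{\lambda\ne0,\ \lambda_1\le t}\dim V_\lambda\,
 \Tr\bigl(\widehat\mu_\rho(\lambda)^T\,g^{-1}|_{V_\lambda}\bigr),
\]
where the superscript $T$ is a power. Since $\Phi$ has mean zero, $f$ may be replaced by $f-a$ in the integral. It remains to show that $\norm\Phi_\infty\le\eta$.

Use~\eqref{eq:norm}, \eqref{eq:dim}, and $\sum_{m=1}^tD_m^2\le D_t^3$. Grouping the weights by their number of rows,
\[
 \norm\Phi_\infty\le\sum_{\lambda\ne0,\ \lambda_1\le t}(\dim V_\lambda)^2\norm{\widehat\mu_\rho(\lambda)}^T
 \le2\sum_{r\ge1}\Bigl(D_t^3\,e^{-c_1g_\rho(t)T/n}\Bigr)^r .
\]
For a suitable absolute $C$, the ratio of this geometric series is at most $\eta/4$. This proves~\eqref{eq:poly}.

For the converse, let $u=2\lfloor t/2\rfloor$ and $f(g)=g_{11}^u$. With probability $(1-2/n)^T$, the first coordinate is never selected, and then $f(X_T)=1$. Hence
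\[
 \E f(X_T)\ge e^{-4T/n}\ge D_t^{-1/32}.
\]
The even moments of a coordinate on the sphere give
\[
 \norm f_{L^2(\Haar)}^{-2}=\prod_{j=1}^u\Bigl(1+\frac{n-1}{2j-1}\Bigr)
 \ge\prod_{j=1}^u\Bigl(1+\frac nj\Bigr)^{1/4}=D_u^{1/4}\ge D_t^{1/8}.
\]
We used $1+y/4\ge(1+y)^{1/4}$, and $D_t\le D_{2u}\le D_u^2$. Thus $\E f(X_T)\ge D_t^{1/32}\norm f_{L^2(\Haar)}$. As $D_t\ge n^2/2$, the factor exceeds two for large $n$.
\end{proof}

\section{Transport distance by heat smoothing}\label{sec:W}
Let $\beta_s$ be the heat kernel measure of the Laplace--Beltrami operator at time $s$. It acts on $V_\lambda$ by the scalar $e^{-sc(\lambda)}$, where
\[
 c(\lambda)=\frac12\sum_i\lambda_i(\lambda_i+n-2i)\ge\frac12\sum_i\lambda_i^2 .
\]
For the defining representation, $c=(n-1)/2$. Consequently
\[
 \int\norm{g-I}_{\HS}^2\,d\beta_s(g)=2n(1-e^{-s(n-1)/2})\le n^2s .
\]
The Riemannian distance is at most $\pi/2$ times the chord distance, and the diameter is at most $\pi\sqrt n$. Both facts follow from the planar normal form of a rotation.

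Fix $s=\delta^2/(\pi^2n)$. Convolution with $\beta_s$ then moves any probability $\sigma$ by at most $\delta\sqrt n/2$ in $W_2$. By Plancherel, the chi-squared divergence of $\sigma*\beta_s$ from Haar measure is
\begin{equation}\label{eq:chi}
 \chi^2(\sigma)=\sum_{\lambda\ne0}\dim V_\lambda\,\norm{\widehat\sigma(\lambda)}_{\HS}^2\,e^{-2sc(\lambda)} .
\end{equation}
Its total-variation distance from $\Haar$ is at most $\chi(\sigma)$. A maximal coupling gives
\begin{equation}\label{eq:smooth}
 W_2(\sigma,\Haar)\le\tfrac12\delta\sqrt n+\pi\sqrt n\,\chi(\sigma)^{1/2}.
\end{equation}

\begin{lemma}[The cost of one row]\label{lem:Z}
For an absolute constant $C_1$,
\[
 Z:=\sum_{m\ge1}D_m^2e^{-sm^2/2}\le\delta^{-C_1n}.
\]
\end{lemma}
\begin{proof}
The binomial theorem gives $D_m\le\delta^{-n}e^{\delta(n+m)}$. Also
$sm^2/2\ge4\delta m-8\delta^2/s=4\delta m-8\pi^2n$.
The $m$th term is thus at most $\delta^{-2n}e^{(1+8\pi^2)n}e^{-2\delta m}$. Sum over $m$ and use $\delta\le1/2$.
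\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:W}]
By invariance of the metric, take $X_0=I$, and let $\sigma$ be the law of $X_T$. In view of~\eqref{eq:smooth}, it suffices to show $\chi^2(\sigma)\le(\delta/2\pi)^4$. We have
$\norm{\widehat\sigma(\lambda)}_{\HS}^2\le\dim V_\lambda\,\norm{\widehat\mu_\rho(\lambda)}^{2T}$.
Split~\eqref{eq:chi} according to whether $\lambda_1\le M$, where $M=\lceil C_2n^{3/2}\delta^{-2}\rceil$.

In the first part use~\eqref{eq:norm}. In the second use $\norm{\widehat\mu_\rho(\lambda)}\le1$ and
$e^{-s\lambda_1^2}\le e^{-sM^2/2}e^{-s\lambda_1^2/2}$.
Together with~\eqref{eq:dim}, this gives
\begin{equation}\label{eq:chisum}
 \chi^2(\sigma)\le2\sum_{r\ge1}\Bigl(Ze^{-2c_1g_\rho(M)T/n}\Bigr)^r
 +2e^{-sM^2/2}\sum_{1\le r\le n/2}Z^r .
\end{equation}
By Lemma~\ref{lem:Z}, the second term is at most
$n\delta^{-C_1n^2}\exp\bigl(-C_2^2n^2/(2\pi^2\delta^2)\bigr)$.
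This is less than $\frac12(\delta/2\pi)^4$ for a large absolute $C_2$. The first term obeys the same bound once
\[
 T\ge Cn^2\log(1/\delta)/g_\rho(M).
\]
Lemma~\ref{lem:local} gives $1/g_\rho(M)\le C_\rho\log^2(n/\delta)$. For a gapped law, $1/g_\rho(M)\le C_\rho$.
\end{proof}

\begin{lemma}[Counting lower bound]\label{lem:count}
Let $n\ge4$ and $\delta\le2^{-16}$. If $\sigma$ is supported on $L$ points and $W_2(\sigma,\Haar)\le\delta\sqrt n$, then $\log L\ge cn^2\log(1/\delta)$.
\end{lemma}
\begin{proof}
By Markov's inequality, the $L$ balls of chord radius $2\delta\sqrt n$ about the support carry at least half of Haar measure. We bound the measure of one ball.

If $\norm{g-I}_{\HS}\le2\delta\sqrt n$, at most $n/16$ columns satisfy $|ge_i-e_i|>8\delta$. So at least $n/4$ of the first $\lfloor n/2\rfloor$ columns satisfy the reverse inequality. Given its predecessors, each of the first $\lfloor n/2\rfloor$ columns of a Haar matrix is uniform on a unit sphere of dimension $p\ge n/2$. A cap of chord radius $y\le1$ on that sphere has measure at most $y^p$. The conditional probability of lying within $8\delta$ of $e_i$ is therefore at most $(16\delta)^{n/2}$.

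Summing over the possible sets of columns, the ball has measure at most
$2^n(16\delta)^{n^2/8}\le\delta^{5n^2/64}$.
Hence $2L\ge\delta^{-5n^2/64}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exponent}]
Take $\delta=\epsilon/\sqrt n$. The upper bounds are Theorem~\ref{thm:W}. If $\rho$ has $m$ atoms, $X_T$ takes at most $(mN)^T$ values. Lemma~\ref{lem:count} then requires $T\log(mN)\ge cn^2\log(\sqrt n/\epsilon)$.
\end{proof}

\section{What the theorems do and do not say about the logarithm}\label{sec:limits}
For a finitely supported gapped law, Corollary~\ref{cor:exponent} leaves a factor $\log n$ undecided. The reason is visible in its proof. The choice of a plane carries about $2\log n$ units of entropy, and the lower bound allows all of it to be used. The upper bound extracts only a constant amount from each step. When the planes supply no entropy, the two bounds agree.

\begin{proposition}[Frozen planes]\label{prop:frozen}
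Let $\rho$ be uniform on $\{\theta,-\theta\}$, where $\cos\theta$ is algebraic and $\theta\notin\frac\pi4\mathbb Z$. Let $\sigma_{\mathbf e}$ be the law of $X_T$ given the sequence $\mathbf e=(e_1,\dots,e_T)$ of planes. For $n\ge4$ and $\delta\le2^{-16}$, the least $T$ with
$\E_{\mathbf e}W_2(\sigma_{\mathbf e},\Haar)\le\delta\sqrt n$
is of order $n^2\log(1/\delta)$, with constants depending only on $\theta$. At fixed accuracy it is of order $n^2\log n$.
\end{proposition}
\begin{proof}
Each $\sigma_{\mathbf e}$ has at most $2^T$ atoms, so Lemma~\ref{lem:count} gives the lower bound.

Let $S_e$ be the average of $R_e(\pm\theta)$ in $V_\lambda$. Then $\E_eS_e^*S_e=\widehat\mu_{\rho*\rho}(\lambda)$. The law $\rho*\rho$ has an atom at $2\theta$, so it is gapped by Lemma~\ref{lem:local}. Conditioning on one plane at a time and using Proposition~\ref{prop:norm},
\[
 \E_{\mathbf e}\norm{S_{e_T}\cdots S_{e_1}}_{\HS}^2
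 \le\dim V_\lambda\,\norm{\widehat\mu_{\rho*\rho}(\lambda)}^T
 \le\dim V_\lambda\,e^{-c_\theta r(\lambda)T/n}.
\]
As in~\eqref{eq:chisum}, $\E_{\mathbf e}\chi^2(\sigma_{\mathbf e})\le2\sum_{r\ge1}(Ze^{-c_\theta T/n})^r$. This is at most $(\delta/2\pi)^4$ when $T\ge C_\theta n^2\log(1/\delta)$. Average~\eqref{eq:smooth} and apply Jensen's inequality.
\end{proof}

The additional factor $\log^2n$ for a general law has a different origin. It comes entirely from the three-dimensional estimate (V), and it disappears for any law that is shown to be gapped. No total-variation statement is possible for atomic laws, since $X_T$ then takes countably many values.

\section{Scope of the argument}\label{sec:scope}
The constant $c_0$ is explicit and extremely small. We have not tried to improve it, and the results concern orders of magnitude only. The tests are a device for bounding an eigenvalue and add no steps to the walk.

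The proof of Theorem~\ref{thm:main} uses little that is special to real scalars. Let $H$ be defined on $\mathrm U(n)$ in the same way, with $P_{ij}$ the projection onto vectors fixed by the coordinate copy of $\mathrm U(2)$.

\begin{proposition}[Unitary groups]
Let $n\ge3$, and let a highest weight of $\mathrm U(n)$ have $r_+$ positive and $r_-$ negative entries. The least eigenvalue of $H$ in that representation lies between $c\max(r_+,r_-)/n$ and $2\max(r_+,r_-)/n$, with $c>0$ absolute.
\end{proposition}
\begin{proof}
Put $r=\max(r_+,r_-)$. By interlacing, $\mathrm U(n-d)$ has a fixed vector exactly when $d\ge r$. This replaces Lemma~\ref{lem:rows}.

Spherical harmonics on the complex sphere in $\mathbb C^b$ have a bidegree $(p,p')$, and~\eqref{eq:zonal} holds with the disc polynomials~\cite[Chapter 11]{VK}. Their value at zero is $0$ for $p\ne p'$ and $(-1)^p\binom{p+b-2}p^{-1}$ for $p=p'$. The polynomial of bidegree $(1,1)$ is $(b|s|^2-1)/(b-1)$. For $p=p'\ge2$, the value at zero has modulus at most $2/(b(b-1))\le3/(b^2-1)$.

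So~\eqref{eq:values} holds with bidegree $(1,1)$ in place of degree two. Lemmas~\ref{lem:poles} and~\ref{lem:quadratic} and Sections~\ref{sec:one} and~\ref{sec:run} then apply with this substitution. The trivial bound $r\le n/2$ becomes $r\le n$, which halves the constant.
\end{proof}

\subsection*{Classical inputs and what is proved here}
Theorem~\ref{thm:main} rests on the branching rule and the formulas for zonal spherical functions. It does not assume the classical gap. The mixing theorems also use standard Fourier analysis on $\SO(n)$, and the cited results (V) and (BG) enter only through Lemma~\ref{lem:local}. The estimate for one test, the supermartingale argument, and the upper and lower mixing bounds are proved above.

\subsection*{AI-assistance disclosure}
This manuscript was written by an AI system. No step depends on numerical or symbolic computation by machine.

\end{document}
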